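\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sA}{\mathsf A}
\newcommand{\sM}{\mathsf M}
\newcommand{\ep}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\en}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ang}[1]{\langle #1\rangle}
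\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Area}{Area}

\title[Existence of embedded minimal surfaces]{Existence of embedded minimal surfaces in manifolds of dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every closed Riemannian manifold of dimension at least five is shown to contain infinitely many closed, connected, orientable, embedded minimal surfaces. They can be chosen so that their tangent planes equidistribute, and no genericity assumption is made on the metric. The surfaces come from a large random collection of small spheres, which are not themselves minimal, by inserting catenoidal necks at some of the places where two spheres almost meet. Most necks are selected by a discrepancy argument. The rest are selected at random, with probabilities supplied by a fixed point theorem, and a concentration inequality shows that the spheres move too little to collide.
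\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statements}
Let $M$ be a closed, connected, smooth Riemannian $n$-manifold. Let $G$ be its bundle of oriented tangent $2$-planes, and $\mu_*$ the natural probability measure on $G$. Cheng and Zhou \cite{CZ} proved that when $n$ is $4$ or $5$, the manifold $M$ contains a closed minimal surface, possibly with branch points and self-intersections. Nguyen \cite{Ng} has since found two such surfaces for every $n\ge4$. We show that from dimension five onward there are infinitely many, with neither branch points nor self-intersections.

\begin{thm}\label{thm:main}
Suppose $n\ge5$. Then $M$ contains a sequence of closed, connected, oriented, smoothly embedded minimal surfaces $S_i$ such that $\Area(S_i)\to\infty$ and
\[
\lim_{i\to\infty}\frac1{\Area(S_i)}\int_{S_i}F(T_pS_i)\,dp=\int_GF\,d\mu_*\qquad\text{for all }F\in C^0(G).
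\]
\end{thm}

\begin{coro}
Every closed Riemannian manifold of dimension at least five contains infinitely many distinct closed embedded minimal surfaces, and their union is dense.
\end{coro}

\begin{rmk}
To our knowledge, even the existence of one closed embedded minimal surface for an arbitrary metric was open in each of these dimensions. The case $n=4$ is not covered. The proof starts from disjoint surfaces in general position, and this requires $n\ge5$.
\end{rmk}

The proof is a gluing construction with a small parameter $h$. Write $L=\log(1/h)$.

\begin{itemize}
\item We choose a probability distribution on small $2$-spheres in $M$ whose average is a stationary varifold, nondegenerate modulo Killing fields. We sample about $Lh^{3-n}$ spheres from it. Each sphere then passes within distance $h$ of the others at about $L/h$ points, which we call contacts. After two small perturbations, the contacts are evenly spread and distinct spheres are almost $L^{-1/2}h$ apart.

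\item At a contact one can insert a small Hoffman--Osserman catenoid, whose ends are parallel to the two tangent planes. It acts like a spring, pulling the spheres together with a force of order $h/L$. The graph of contacts has strong expansion properties. By duality, the mean curvature of the spheres can be balanced by necks with fractional weights in $[0,1]$. We round these weights to $0$ or $1$ with the Beck--Fiala theorem.

\item It remains to correct the glued surface to a minimal one while moving nearby spheres, relative to each other, by less than their distance. The linearized operator is uniformly invertible in an energy norm. But there are polynomially many necks and only logarithmic room, so this does not give the required bound in $L^\infty$. We therefore add a family of weaker necks, each present independently at random. The energy estimate shows that the displacement concentrates around its mean. A fixed point theorem lets us choose the probabilities so that the mean is small.
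\end{itemize}

\subsection{Context}
Almgren \cite{Al} produced stationary integral varifolds of every dimension in a closed Riemannian manifold. In codimension one their regularity is due to Pitts \cite{Pi} and Schoen--Simon \cite{SS}. Yau \cite{Yau} asked for infinitely many minimal surfaces in every closed $3$-manifold. This was settled by Song \cite{So}, after work of Marques and Neves \cite{MN}. For generic metrics in dimensions three to seven, minimal hypersurfaces are dense \cite{IMN} and equidistribute on average \cite{MNS}. See \cite{DH} for equidistribution of tangent planes in an anisotropic setting.

In higher codimension, minimal surfaces have mostly been found as conformal harmonic maps. Sacks and Uhlenbeck \cite{SU} and Schoen and Yau \cite{SY} did this under topological hypotheses, and Rivi\`ere \cite{Ri} proposed a min-max route to infinitely many solutions. The results of \cite{CZ} and \cite{Ng} quoted above need no topological hypothesis. Such methods do not by themselves control branch points or self-intersections. These can be removed by perturbing the metric, as in the work of Moore \cite{Mo} and White \cite{Wh}. In this way Nguyen \cite[Theorem 1.2]{Ng} obtains a dense family of embedded minimal surfaces for $n\ge5$ and a \emph{generic} metric. That is the earlier result closest to Theorem \ref{thm:main}.

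Our method has different sources. Joining sheets by small catenoids subject to balancing conditions is familiar from the work of Kapouleas \cite{Ka} and Traizet \cite{Tr}, where the sheets are close to minimal surfaces given in advance. Assembling a closed surface from an evenly distributed supply of pieces is in the spirit of Kahn and Markovic \cite{KM}. The necks are due to Hoffman and Osserman \cite{HO}, and their collective effect resembles the capacitary term of Cioranescu and Murat \cite{CM}.

\subsection{Notation}
Put $d=n-4$, $\delta=\frac1{10d}$ and $\gamma=\frac1{30n}$. Fix $\ep>0$ small in terms of $n$. All statements are for $h$ sufficiently small. Constants in $\ls$, $\asymp$, $O(\cdot)$ and $L^C$ are independent of $h$. The constant in an exponent $O(\ep)$ depends only on $n$. Let
\[
N=\lceil Lh^{-d-1}\rceil,\qquad \eta=L^{-\frac{1-\delta}{d+1}},\qquad h_0=h,\quad h_1=L^\ep h,\quad h_2=\eta h .
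\]
There will be $N$ spheres and three classes of contacts, with gaps of order $h_j$. The force of a neck, the number of contacts per unit area, and their product have the orders
\[
c_j=h_j/L,\qquad K_j=Nh_j^d,\qquad \kappa_j=K_jc_j .
\]
Thus $\kappa_0\asymp1$, $\kappa_1\asymp L^{(d+1)\ep}$ and $\kappa_2\asymp L^{-1+\delta}$. Along the spheres we use the lengths
\[
\ell=h^{1/2},\quad \varrho=L^{-50n}\ell,\quad b=b_1=(L^\ep/K_0)^{1/2},\quad b_2=(L^\ep/K_2)^{1/2},\quad \lambda=L^{10}\ell .
\]
They satisfy $\varrho\ll b\ll b_2\ll\ell\ll\lambda$ and $b^2\asymp L^\ep c_0$. Across the spheres we use
\[
a_1=L^5h,\quad a_2=L^{-1/2}h,\quad a=L^{-2\ep}a_2,\quad R=L^{-\delta}a_2,\quad R_1=L^{-1+\ep}R .
\]
The exponents are chosen so that
\begin{equation}\label{eq:scales}
a_2\le L^{-\delta/2}h_2,\qquad R\le L^{-3\delta/2}h_2,\qquad R_1\le L^{-\delta}c_2,\qquad L^{O(\ep)}h^2\eta^{d+2}\le L^{-\delta}R^2 .
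\end{equation}
For a vector field $Y$ we write $\Exp_Y(p)=\exp_pY(p)$. Tangential and normal parts along a surface are denoted by $\top$ and $\perp$. Vectors at nearby points are compared in normal coordinates.

\subsection{Organization}
Section \ref{sec:setup} introduces the spheres and lists their properties. Section \ref{sec:forces} balances the forces. Section \ref{sec:necks} studies the area functional on the glued surfaces. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. The spheres are constructed in Appendix \ref{app:sheets}, and Appendix \ref{app:poincare} proves the Poincar\'e inequalities that they satisfy.

\section{Setting up the gluing problem}\label{sec:setup}

\subsection{A stationary cloud of spheres}
Let $\mu$ be a smooth positive density on $G$, regarded as a varifold. Let $\cQ_\mu(Y,Y)$ be the second derivative at $t=0$ of the mass of $(\Exp_{tY})_\#\mu$. Write $\mathsf S$ for the symmetric part of $\nabla Y$, and $\mathsf S^\circ_P$ for the trace-free part of its restriction to a subspace $P$. Then
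\begin{equation}\label{eq:Q}
\cQ_\mu(Y,Y)=\int_G\Big(\tr_P\big(\ang{\nabla Y,\nabla Y}-\mathrm{Rm}(\cdot,Y,Y,\cdot)\big)-2|\mathsf S_P^\circ|^2\Big)d\mu(P).
\end{equation}
The symbol of this form at a covector $\xi$ is $v\mapsto\int|P\xi|^2|P^\perp v|^2d\mu$, so it is strongly elliptic.

\begin{prop}\label{prop:cloud}
Let $\tau>0$. There are a closed manifold $\Theta$ with a smooth positive probability density, a ball in $\RR^n$ containing an oriented round $2$-sphere $S$, and a smooth family $(\iota_\theta)_{\theta\in\Theta}$ of embeddings of this ball into $M$, with the following properties.
\begin{enumerate}
\item[(a)] For each $w\in S$, the map $\theta\mapsto d\iota_\theta(T_wS)$ is a submersion onto $G$.
\item[(b)] The average $\mu$ of the varifolds $\iota_\theta(S)$ is stationary. After normalization, its density with respect to $\mu_*$ is within $\tau$ of $1$.
\item[(c)] The kernel of $\cQ_\mu$ is the space of Killing fields.
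\end{enumerate}
\end{prop}

\begin{proof}
Consider smooth functions $\rho$ on the bundle of tangent $3$-planes $\Lambda$, with $|\rho-1|<\min(\tau,1)/2$, such that on each fiber $\rho-1$ is orthogonal to all functions of the form $\Lambda\mapsto\tr_\Lambda B$. Let $\mu_\rho$ be the law of a uniformly random oriented $2$-plane in a $3$-plane chosen with density $\rho$. Expressions $\tr_PB$ have the same integral for $\mu_\rho$ as for $\mu_*$. Hence $\mu_\rho$ is stationary, and \eqref{eq:Q} gives
\[
\cQ_{\mu_\rho}(Y,Y)=\cQ_{\mu_*}(Y,Y)-C\int(\rho-1)|\mathsf S^\circ_\Lambda|^2,\qquad C>0 .
\]
Choose $\rho$ so that the kernel has the least possible dimension, and let $Y$ lie in the kernel.

Suppose $Y$ is not conformal. At some point take orthonormal eigenvectors $e_1,\dots,e_4$ of $\mathsf S$, the first two with different eigenvalues. Along $\Lambda_t=\mathrm{span}(e_1\cos t+e_2\sin t,e_3,e_4)$, the function $|\mathsf S^\circ_{\Lambda_t}|^2$ has a nonzero $\cos4t$ term, and no $\tr_{\Lambda_t}B$ does. So the component $\rho'$ of $|\mathsf S_\Lambda^\circ|^2$ orthogonal to the traces is nonzero. Therefore $\cQ_{\mu_{\rho+t\rho'}}=\cQ_{\mu_\rho}-t\cQ'$ with $\cQ'(Y,Y)>0$. By minimality the kernels have the same dimension for small $t$, so they contain fields $Y_t\to Y$. Pairing $Y_t$ with $Y$ gives $\cQ'(Y_t,Y)=0$, a contradiction. Thus $Y$ is conformal, and Bochner's formula gives
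\[
0=\cQ_{\mu_*}(Y,Y)=C'\Big(\frac2n-1\Big)\int_M(\mathrm{div}\,Y)^2,\qquad C'>0 .
\]
So $Y$ is Killing. Conversely, Killing fields lie in the kernel for any stationary varifold.

Let $\Theta$ be the orthonormal frame bundle, weighted by the value of $\rho$ on the span of the first three vectors. Use the exponential map in the frame $\theta$ to embed the sphere of radius $r$ in $\RR^3\times\{0\}$. For small $r$ property (a) holds, and the average $\mu_r$, divided by $4\pi r^2$, converges smoothly to $\mu_\rho$ as $r\to0$. The implicit function theorem in H\"older spaces gives a small field $W$ and a Killing field $K$ such that the first variation of $(\Exp_W)_\#\mu_r$ is
\[
Y\mapsto\int_M\ang{K,Y}\circ\Exp_W .
\]
Taking $Y=K$ shows that $K=0$. The field $W$ is smooth by elliptic regularity. Compose all the embeddings with $\Exp_W$. Then (c) follows from upper semicontinuity of the nullity.
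\end{proof}

Fix such a family. Let $\pr$ be the $L^2$-projection onto the Killing fields. The form $\cQ^+=\cQ_\mu+\ang{\pr\cdot,\cdot}_{L^2}$ is invertible.

\subsection{Sheets and contacts}
We work with a disjoint union $\Sigma$ of $N$ oriented embedded spheres, called \emph{sheets}. Its mean curvature vector is $H$. On normal fields, $\nabla$ denotes the normal connection.

A \emph{contact} $e$ is a short geodesic segment that joins two different sheets and is orthogonal to both. We require that the oriented tangent planes $P_\pm$ at its ends be nearly opposite, with both principal angles in $(\alpha_0/2,3\alpha_0)$. The small constant $\alpha_0$ is fixed in Lemma \ref{lem:neck}. The length $h_e$ of the segment is the \emph{gap}. Its midpoint is $o_e$, and its unit direction, pointing toward $P_+$, is $\nu_e$.

Start with normal coordinates at $o_e$. Since $P_+\cap P_-=0$, a change of coordinates $z\mapsto z+O(|z|^2)$ turns the two sheets into the planes $P_\pm\pm\frac12h_e\nu_e$. In these \emph{adapted coordinates} the metric is Euclidean up to $O(|z|)$. The \emph{$\rho$-discs of $e$} are the discs of radius $\rho$ about the two ends of $e$ in these planes. Fix a cutoff $\chi_0$ equal to $1$ near $[0,1]$ and to $0$ near $[2,\infty)$. The function
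\[
\beta(z)=-\tfrac1{2\pi}\Delta\big(\chi_0(|z|/\varrho)\log(|z|/\varrho)\big),\qquad z\in\RR^2\setminus\{0\},
\]
is supported in $\varrho<|z|<2\varrho$ and has integral $1$. For a normal field $\psi$ on $\Sigma$, the averaged change of the gap is
\[
g_e(\psi)=\int_{P_+}\beta\,\nu_e\cdot\psi-\int_{P_-}\beta\,\nu_e\cdot\psi .
\]

For $b\le r\le\ell$, cover the sheets by discs $Q$ of radius $r$ centered on maximal $r/10$-separated sets. Define
\[
|\psi|_Q^2=r^{-2}\int_Q|\psi|^2+\int_Q|\nabla\psi|^2,\qquad \|\psi\|_{\infty,r}=\max_Q|\psi|_Q,
\]
\[
\|\psi\|_{1,r}=r^2\sum_Q|\psi|_Q,\qquad [\psi]_r=r^2\sum_Q\|\nabla\psi\|_{L^2(Q)} .
\]
Note that $\|\psi\|_{1,b}\ls\|\psi\|_{1,r}\ls L\|\psi\|_{1,b}$. We often use the following two-dimensional fact. The mean of $\psi$ over a disc or circle in $Q$ of radius at least $\varrho$ differs from its mean over $Q$ by at most $C\log L$ times its Dirichlet norm on $Q$. For vector fields on $M$, set
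\[
\|Y\|_\sharp=\int_M\sup_{B(p,b)}(|Y|+|\nabla Y|)\,dp,\qquad \ang{Y}_p^2=\sum_{k=0}^{n+10}b^{2\max(k-1,0)}\,\mathrm{mean}_p|\nabla^kY|^2 .
\]
Here $\mathrm{mean}_p$ is a smoothly weighted mean over $B(p,2b)$. We put $\ang Y=\sup_p\ang Y_p$.

Moving all sheets by one vector field hardly changes the gaps, so we separate such motions from the others. For $r\in\{b,b_2,\ell\}$ fix a maximal $r/10$-separated set of points $o\in M$. Fix a partition of unity $\vartheta_o$ at scale $r$, with $\vartheta_o$ supported in $B(o,r/5)$ and equal to $1$ on $B(o,r/100)$. Let $\cP_o$ be the space of fields $v+sz$, with $v\in\RR^n$ and $s\in\RR$, in normal coordinates $z$ at $o$. Put
\[
\cX_r=\Big\{\sum_o\vartheta_oY_o:\ Y_o\in\cP_o\Big\}.
\]
Let $\Sigma'$ be $\Sigma$ with the $3\varrho$-discs of the selected contacts removed. Define $T_r\psi=\sum\vartheta_oY_o$, where $Y_o\in\cP_o$ minimizes $\int_{\Sigma'\cap B(o,r/2)}|\psi-Y_o^\perp|^2$. With $T=T_\ell$, write
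\[
\psi^\circ=\psi-(T\psi)^\perp,\qquad \widehat\psi=\psi^\circ+T\psi,\qquad \en{\psi}^2=\int_\Sigma\big(\ell^{-2}|\psi^\circ|^2+|\nabla\psi^\circ|^2\big)+N\|T\psi\|^2_{H^1(M)} .
\]

\begin{prop}\label{prop:sheets}
There are sheets and sets of contacts $E_0,E_1,E_2$ with the following properties.
\begin{enumerate}
\item[(a)] The sheets are uniformly bi-Lipschitz embeddings of $S$, with $|\nabla^k\mathrm{II}|\ls b^{-k}$ for each $k\ge0$. A ball of radius $\rho\in[\varrho,1]$ meets $\asymp N\rho^{n-2}$ sheets. For Lipschitz functions $F$ on $G$ and vector fields $Y$,
\begin{gather}
\Big|\frac1N\int_\Sigma F-\int_GF\,d\mu\Big|\ls h^\gamma\int_M\sup_{B(p,b)}\big(|F|+b|\nabla_{\rm hor}F|+|\nabla_{\rm vert}F|\big)dp,\label{eq:sample}\\
\Big|\int_\Sigma H\cdot Y\Big|\le\lambda N\|Y\|_\sharp .\label{eq:stress}
\end{gather}
\item[(b)] Distinct sheets are at distance at least $a$. If $e\in E_j$, then $h_j/2<h_e<3h_j$, and no third sheet comes within $a_1$ of the $9\varrho$-discs of $e$.
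\item[(c)] For $j=0,1$, a disc of radius $b$ in a sheet meets $\ls K_jb^2$ contacts of $E_j$. A disc of radius $b_2$ meets $\ls K_2b_2^2=L^\ep$ contacts of $E_2$.
\item[(d)] For $j=1,2$ and $r=b_j$, every normal field $\psi\in H^1$ satisfies
\begin{gather}
\|\psi-(T_r\psi)^\perp\|_{1,r}\ls\frac1{K_j}\sum_{e\in E_j}g_e(\psi)_++(\log L)[\psi]_r+L\ell\|\psi\|_{1,r},\label{eq:P1}\\
\en\psi^2\ls\int_\Sigma\big(|\nabla\psi|^2+|\psi|^2\big)+\frac1L\sum_{e\in E_0}g_e(\psi)^2 .\label{eq:P2}
\end{gather}
\item[(e)] The graph with the sheets as vertices and $E_0$ as edges is connected.
\end{enumerate}
\end{prop}

\begin{proof}
See Appendices \ref{app:sheets} and \ref{app:poincare}.
\end{proof}

By \eqref{eq:sample} and (c), the least squares problems defining $T_r$ are uniformly nondegenerate. So $\sup_{B(o,r)}|Y_o|$ is bounded by a constant times the mean of $|\psi|$ on $\Sigma\cap B(o,r)$. The fit reproduces constant fields. The Poincar\'e inequality on balls of $M$ therefore gives, for $r\in\{b,b_2,\ell\}$,
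\begin{equation}\label{eq:T}
\begin{gathered}
N\|T_r\psi\|_\sharp\ls r^{-1}\|\psi\|_{L^1},\qquad \|T_rY^\perp\|_\sharp\ls\|Y\|_\sharp,\qquad \|Y^\perp\|_{1,b}\ls N\|Y\|_\sharp,\\
[Y^\perp]_r+\|(Y^\perp)^\circ\|_{1,r}+\|TY^\perp-Y\|_{L^1(\Sigma)}\ls L\ell N\|Y\|_\sharp .
\end{gathered}
\end{equation}
If $W\in\cX_r$, then $\ang W_p$ is bounded by a constant times the mean of $|W|+|\nabla W|$ on $B(p,3r)$. Finally, since $\nu_e$ is normal to both sheets,
\begin{equation}\label{eq:gY}
|g_e(Y^\perp)|\ls\varrho\sup_{B(o_e,3\varrho)}(|Y|+|\nabla Y|).
\end{equation}

\section{Analytical tools (I): Balancing forces}\label{sec:forces}

\subsection{Forces}
A \emph{force} is a continuous linear functional on the normal $H^1$ fields of $\Sigma$. Normal fields are regarded as forces by integration. Let $\|f\|_r$ be the least $m$ such that
\begin{equation}\label{eq:force}
|f(\psi)|\le m\|\psi\|_{1,r}\quad\text{for all }\psi,\qquad |f(Y^\perp)|\le m\lambda N\|Y\|_\sharp\quad\text{for all }Y .
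\end{equation}
The second condition says that the forces on different sheets nearly cancel at scales above $\lambda$. From \eqref{eq:T} we obtain three rules:
\begin{equation}\label{eq:rules}
\begin{aligned}
|f(\psi)|&\le m\|\psi\|_{1,b}&&\Longrightarrow&\|f\|_{b_2}&\ls m/\lambda,\\
|f(\psi)|&\le m\|\psi^\circ\|_{1,b_2}&&\Longrightarrow&\|f\|_{b_2}&\ls m,\\
|f(\psi)|&\le mN\|T\psi\|_\sharp&&\Longrightarrow&\|f\|_{b_2}&\ls m/\ell .
\end{aligned}
\end{equation}

For a normal field $u$ let $\cD u(\psi)=\int_\Sigma\ang{\nabla u,\nabla\psi}$. For any field $\xi$ along $\Sigma$, the second derivative of the area of $\exp(t\xi)$ is
\[
q(\xi,\xi)=\int_\Sigma\Big(|(\nabla\xi)^\perp|^2+2\det(\nabla\xi)^\top-\tr\mathrm{Rm}(\cdot,\xi,\xi,\cdot)\Big).
\]
The tangent planes have bounded derivative. Integrating by parts, in the determinant only for the first inequality, gives
\begin{equation}\label{eq:q}
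\begin{gathered}
|q(\xi,\xi')-\cD\xi^\perp(\xi'^\perp)|\ls\int_\Sigma\Big(|\xi'|(|\xi|+|\nabla\xi|)+|\xi||\nabla\xi'^\perp|\Big),\\
|q(V,\xi')|\ls\|V\|_{C^2(M)}\int_\Sigma|\xi'| .
\end{gathered}
\end{equation}
The force produced by moving all sheets by a vector field $V$ is defined to be
\[
\cL V(\psi)=q(V,\widehat\psi)+N\ang{\pr V,T\psi}_{L^2}.
\]
To each $e\in E_j$, Section \ref{sec:model} assigns a number $c_e\asymp c_j$. A neck at $e$ will exert the force $c_eg_e$.

\subsection{Fractional necks}

\begin{lemm}\label{lem:flow}
Let $j\in\{1,2\}$ and $r=b_j$. There is a finite-dimensional space $\cV_j$ of smooth vector fields with the following property. Whenever $\|f\|_r\le m$, there are weights $(w_e)_{e\in E_j}$, a normal field $u$, and $V\in\cV_j$ such that
\[
f+\sum_{e\in E_j}w_ec_eg_e+\cD u+\cL V=0,
\]
\[
0\le w_e\le L^\ep m/\kappa_j,\qquad \|u\|_{\infty,b}\le L^\ep r^2m,\qquad \ang V\le L^2\lambda m .
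\]
\end{lemm}

\begin{proof}
It suffices to solve the equation up to an error of norm $m/2$, with half the stated bounds, and then sum a geometric series. We take $m=1$.

\emph{Step 1: the field $V$.} Define a projection $I$ onto $\cX_r$ by $IY=\sum\vartheta_oY_o$, where $Y_o$ is the least squares fit to $Y$ for a smooth weight supported in $B(o,r/100)$. Then $\|IY\|_\sharp\ls\|Y\|_{W^{1,1}}$. Define a vector field $F$ by $N\int_M\ang{F,Y}=-f((IY)^\perp)$. It lies in a fixed finite-dimensional space, and \eqref{eq:force} gives
\[
|\nabla^kF|\ls r^{-k},\qquad \Big|\int_M\ang{F,Y}\Big|\ls\lambda\|Y\|_{W^{1,1}} .
\]
Let $V=(\cQ^+)^{-1}F$. The derivatives of order $k$ of the Green kernel of $\cQ^+$ are $O(\mathrm{dist}^{2-n-k})$. Split the kernel at distances $r$ and $\lambda$. Use the first bound on $F$ for the two inner pieces and the second bound for the outer piece. This gives
\[
|V|+|\nabla V|\ls L\lambda,\qquad |\nabla^kV|\ls r^{2-k}\log L\quad(k\ge2).
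\]
Put $f'=f+\cL V$. By \eqref{eq:q}, $|f'(\psi)|\ls(\log L)\|\psi\|_{1,r}$. For $Y\in\cX_r$, the field $\widehat{Y^\perp}$ differs from $Y$ by the tangential field $(TY^\perp-Y)^\top$. So \eqref{eq:q}, \eqref{eq:T} and \eqref{eq:sample} give
\[
|f'(Y^\perp)|=|\cL V(Y^\perp)-N\cQ^+(V,Y)|\le h^{\gamma/2}\lambda N\|Y\|_\sharp .
\]
By \eqref{eq:T}, the force $\psi\mapsto f'((T_r\psi)^\perp)$ therefore has norm $o(1)$.

\emph{Step 2: the weights.} Apply \eqref{eq:P1} to $-\psi$. It bounds $f'(\psi-(T_r\psi)^\perp)$ by a sum of three sublinear functionals of $\psi$. By the Hahn--Banach theorem,
\[
f'(\psi-(T_r\psi)^\perp)=-\sum_{e\in E_j}w_ec_eg_e(\psi)+f_1(\psi)+f_2(\psi),
\]
where $0\le w_e\ls(\log L)/\kappa_j$, $|f_1(\psi)|\ls(\log L)^2[\psi]_r$ and $|f_2(\psi)|\le L^2\ell\|\psi\|_{1,r}$. In particular $\|f_2\|_r\ls L^3\ell/\lambda=o(1)$.

\emph{Step 3: the field $u$.} We can write $f_1(\psi)=\int\ang{\omega,\nabla\psi}$ with $\|\omega\|_{L^2(Q)}\ls(\log L)^2r^2$. Let $\rho=(\log L)^4r$ and solve $\cD u+\rho^{-2}u=-f_1$. Test this equation with $u$ times a weight decaying exponentially at scale $C\rho$. We get $\|u\|_{\infty,\rho}\ls(\log L)^2r\rho$, and hence
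\[
\|u\|_{\infty,b}+\|u\|_{\infty,r}\ls(\log L)^3r\rho .
\]
The force $f_1+\cD u=-\rho^{-2}u$ thus satisfies the first condition in \eqref{eq:force} with constant $O(1/\log L)$. It is also bounded by $C(\log L)^7[\psi]_r$. So by \eqref{eq:T} it satisfies the second condition with constant $o(1)$.
\end{proof}

\subsection{Rounding}
We use the Beck--Fiala theorem \cite{BF} in its standard matrix form. If the columns of a real matrix $B$ have $\ell^1$ norm at most $t$, and $w\in[0,1]^k$, then there is $\sigma\in\{0,1\}^k$ with $\|B(\sigma-w)\|_\infty\le2t$.

\begin{prop}\label{prop:skeleton}
There are a set $E$ with $E_0\subset E\subset E_0\cup E_1$, a normal field $u_1$, and a vector field $V_1$ such that $\|u_1\|_{\infty,b}\le L^{O(\ep)}c_0$, $\ang{V_1}\le L^3\lambda$, and
\[
f_*:=-H+\sum_{e\in E}c_eg_e+\cD u_1+\cL V_1\quad\text{satisfies}\quad\|f_*\|_{b_2}\le L^{-1+O(\ep)} .
\]
\end{prop}

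\begin{proof}
By \eqref{eq:stress}, \eqref{eq:gY} and Proposition \ref{prop:sheets}(c), the force $-H+\sum_{E_0}c_eg_e$ has $\|\cdot\|_b$ norm $O(\log L)$. Lemma \ref{lem:flow} with $j=1$ balances it with weights $w_e\in[0,1]$, a field $u$ with $\|u\|_{\infty,b}\le L^{3\ep}c_0$, and a field $V_1$ with $\ang{V_1}\le L^3\lambda$.

For $\sigma\in\{0,1\}^{E_1}$, regard $\mathbf s=\sum(\sigma_e-w_e)c_eg_e$ as a normal field. Its $L^1$ norm on a disc of radius $b$ is $O(c')$, where $c'=\kappa_1b^2=L^{O(\ep)}c_0$. Let $\Delta$ be the Laplacian of the normal bundle. Let $t_i=2^ib^2$ range up to $\ell^2$. Take as rows of $B$ the components of $t_ie^{t_i\Delta}(c_eg_e)$ at the points of a $\tau\sqrt{t_i}$-net of $\Sigma$, for a small constant $\tau$. By the Gaussian heat kernel bound, each column has $\ell^1$ norm $O(c_1\log L)$. Choose $\sigma$ by the Beck--Fiala theorem.

Put $m_i=t_i\sup|e^{t_i\Delta}\mathbf s|$. The gradient estimate for the heat semigroup gives
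\[
m_0\ls c',\qquad m_i\le C_\tau c_1\log L+C\tau m_{i-1}.
\]
So $m_i\ls c'\log L$ if $\tau$ is small. Define
\[
u'=-\int_0^\infty e^{-t/\ell^2}e^{t\Delta}\mathbf s\,dt .
\]
The bound on the $m_i$ controls the part $t\ge b^2$ and its gradient. The part $t\le b^2$ is controlled by the local $H^{-1}$ norm of $\mathbf s$, which is $O(c'\log L)$. Hence $\|u'\|_{\infty,b}\ls c'(\log L)^2$.

Let $E=E_0\cup\{e:\sigma_e=1\}$ and $u_1=u+u'$. Then $f_*=\mathbf s+\cD u'=-\ell^{-2}u'$. The last expression verifies the first condition in \eqref{eq:force}. The middle one verifies the second, by \eqref{eq:gY} and \eqref{eq:T}.
\end{proof}

\section{Analytical tools (II): Catenoidal necks}\label{sec:necks}

\subsection{The model neck}\label{sec:model}
Work in adapted coordinates at $e\in E_j$. Let $\alpha_1,\alpha_2$ be the principal angles of $P_+$ and $P_-$, with principal bases $e_1^\pm,e_2^\pm$. Put $\mathbf e_\pm(\theta)=e_1^\pm\cos\theta+e_2^\pm\sin\theta$ and $k=(2\cos\alpha_1+2\cos\alpha_2)^{1/2}$. The map
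\[
X(s,\theta)=e^s\mathbf e_+(\theta)+e^{-s}\mathbf e_-(\theta)+ks\,\nu_e
\]
is harmonic, and a direct computation shows that it is conformal. It is an embedding, because its slices are ellipses at different heights. This is a Hoffman--Osserman catenoid \cite[Proposition 6.6]{HO}.

Choose the small solution $t=t_e$ of $kt\log(\varrho/t)=h_e/2$. Put $\tau_e=\log(\varrho/t)$ and $c_e=2\pi kt$. Then $\tau_e\asymp L$ and $t\asymp c_e\asymp c_j$. The \emph{neck} is the image of $[-\tau_e,\tau_e]\times S^1$ under $tX$. To \emph{open} the contact $e$, replace its $\varrho$-discs by the neck, and replace the annuli $\varrho\le|z|\le2\varrho$ by
\begin{equation}\label{eq:annuli}
z\pm\tfrac12h_e\nu_e+\chi_0(|z|/\varrho)\Big(\pm kt\log(|z|/\varrho)\,\nu_e+\frac{t^2}{|z|}\mathbf e_\mp(\theta)\Big),\qquad z=|z|\mathbf e_\pm(\theta).
\end{equation}
The result is smooth, and the orientations of the sheets extend over it. A \emph{band} is a part of the neck of unit length in $s$. Its size is $\rho=te^{|s|}$.

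In this subsection the metric is Euclidean. For a normal field $Z$ on the neck, let $v(Z)\in\RR^n$ minimize $\int|Z-v^\perp|^2$ over $\{|s|\le1\}$ with respect to area. Fix an even cutoff $\chi(s)$ that equals $1$ for $|s|\le1$, vanishes near $\pm\tau_e$, and has derivatives $O(1/L)$. Let $\cY_e$ be the space of fields
\[
y=Z+\chi\,v(Z)^\top,\qquad Z\in H^1_0\text{ normal},
\]
with the Dirichlet norm $\|y\|$. The tangential term lets the waist translate by much more than its own size without distortion. The Poincar\'e inequality on the cylinder gives, with $v=v(Z)$,
\begin{equation}\label{eq:y}
|v|\ls L^{1/2}\|y\|,\qquad \|y-\chi v\|_{L^2([s,s+1]\times S^1)}\ls(1+|s|)\|y\| .
\end{equation}
Note that $y-\chi v$ is normal. Let $q_e$ be the second variation of the Euclidean area of the neck.

\begin{lemm}\label{lem:neck}
If $\alpha_0$ is small enough, then $q_e$ is invertible on $\cY_e$, with inverse bounded independently of $e$ and $h$.
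\end{lemm}

\begin{proof}
The Gauss map of $X$ extends smoothly over the two ends. So the second variation of the complete catenoid is an elliptic form on a bundle over $S^2$, depending continuously on $(\alpha_1,\alpha_2)$. At $(0,0)$ we have the classical catenoid. There the form belongs to $\Delta+2$ on one normal direction and to $\Delta$ on the other $n-3$, so its nullity is $n$. Hence, for small angles, the Jacobi fields of finite Dirichlet energy are exactly the translations. This fixes $\alpha_0$.

Suppose the lemma fails along a sequence with $h\to0$, $\|y\|=1$ and $q_e(y,\cdot)\to0$. Tangential fields vanishing on the boundary are null for $q_e$. So by \eqref{eq:y}, a subsequence of $y-\chi v$ converges weakly to a normal Jacobi field $Z_\infty$ of finite energy with $v(Z_\infty)=0$. Thus $Z_\infty=0$. The tangent planes converge like $e^{-|s|}$, so \eqref{eq:y} and Rellich's theorem give $(\nabla y)^\top=d\chi\otimes v^\top+o(1)$ in $L^2$. The main term has rank one, and therefore
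\[
\int|(\nabla y)^\perp|^2=q_e(y,y)+o(1)=o(1).
\]
Integrate the $P_\pm^\perp$ component of $\partial_sy$ from the waist to $s=\pm\tau_e$. This shows that both of these components of $v$ are $o(L^{1/2})$. Since $P_+\cap P_-=0$, we get $|v|=o(L^{1/2})$. Then $\|y\|\to0$, a contradiction.
\end{proof}

Next we extend a normal field $u$ on $\Sigma$ over the neck. Regard $u$ near $e$ as taking values in $P_\pm^\perp$. Let $m_\pm$ be its means over the circles $|z|=\varrho$, and put $|m|=|m_+|+|m_-|$. Let $w$ be the projection of $\frac12(m_+-m_-)$ to $(P_++P_-)^\perp$. There is a unique $v\in\RR^n$ whose $P_\pm^\perp$ components are $v_\pm=m_\pm\mp w$. Let $U_\pm$ be the harmonic extension of $u-m_\pm$ from the circle to the $\varrho$-disc. Transfer it to the half $\pm s>0$ of the neck by $|z|=te^{|s|}$, and cut it off in $1\le|s|\le2$. Given $y\in\cY_e$, define
\begin{equation}\label{eq:lift}
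\xi=\chi v+\Big((1-\chi)v_\pm+\frac s{\tau_e}w+U_\pm\Big)^\perp+y\quad\text{on the neck},\qquad \xi=u^\perp\quad\text{on the annuli \eqref{eq:annuli}}.
\end{equation}
These agree on the circles. The area element is even in $s$, and $\partial_sX$ has $\theta$-mean $k\nu_e$. It follows that $v((sw)^\perp)=0$, and so
\begin{equation}\label{eq:gauge}
\xi=\xi^\perp+\chi\,v(\xi^\perp)^\top .
\end{equation}
Every normal $H^1$ field occurs as $\xi^\perp$. When we return to the metric of $M$, we replace $\xi^\perp$ by its projection to the true normal bundle.

\subsection{The area functional}
Fix $p\in[0,1]^{E_2}$ and a vector field $V$ with $\ang V\le2L^3\lambda$. A \emph{state} $\sigma$ declares each $e\in E_2$ to be \emph{open}, \emph{closed} or \emph{virtual}. We write $\sigma_e=1$, $0$ or $p_e$ accordingly. The contacts in $E$ are always open, and those in $E_1\setminus E$ are always closed. Let $S_\sigma$ be obtained from $\Sigma$ by opening the open contacts. A virtual contact has no neck but carries the external force $p_ec_eg_e$. Virtual contacts serve only as the starting point of a continuity argument.

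Consider a vector field $W$, a normal field $u$ on $\Sigma$, and $y=(y_e)\in\bigoplus_e\cY_e$. They determine a field $\xi$ along $S_\sigma$, given by \eqref{eq:lift} near open contacts and by $u$ elsewhere. They also determine the map
\begin{equation}\label{eq:map}
\Exp_W\circ\exp\xi:S_\sigma\to M .
\end{equation}
Its area element at a point $x$ is a function $J$ of $\zeta=(\xi/b,\nabla\xi,W)$. We use the Hilbert norm $|\zeta|^2=|\xi|^2/b^2+|\nabla\xi|^2+\ang W_x^2$. For small $|\zeta|$, the derivatives of $J$ in $\zeta$ up to order four are uniformly bounded. Let $J_2$ be the Taylor polynomial of $J$ of degree two, and set
\[
\widetilde J=J_2+\chi_0(|\zeta|^2/\omega^2)(J-J_2).
\]
Here $\omega$ is smooth, comparable to $h^{1/3}+R_1/\rho$ on the necks, and equal to $h^{1/3}$ away from them. By \eqref{eq:scales}, $\omega\ls L^{-\delta}$. The first three derivatives of $\widetilde J-J_2$ in $\zeta$ are, everywhere,
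\begin{equation}\label{eq:trunc}
O(\omega^2),\qquad O(\omega),\qquad O(1).
\end{equation}
Define
\begin{align*}
\cJ_\sigma(W,u,y)={}&\int_{S_\sigma}\widetilde J+\sum_{e\text{ virtual}}p_ec_eg_e(u)+\frac N2\|\pr W\|_{L^2}^2\\
&+\frac12\sum_{e\text{ open}}\int_{\varrho\text{-discs}}|\nabla(u-U_\pm)|^2+\frac12\sum_{e\text{ not open}}q_e(y_e,y_e).
\end{align*}
The second line is computed in adapted coordinates. It only fixes the variables that do not affect $\xi$.

For a triple $\Phi=(W,u,y)$ we use the local norms
\[
|\Phi|_e=|m|+\|\nabla u\|_{L^2(4\varrho\text{-discs})}+L\varrho\ang W_{o_e}+\|y_e\| ,
\]
and $|\Phi|_e'$, defined in the same way with $L^{-1/2}|m|$ in place of $|m|$. From \eqref{eq:lift}, the $L^2$ norm of $\zeta$ on the neck and the annuli is $O(|\Phi|_e')$. On a band of size $\rho$,
\begin{equation}\label{eq:band}
\|\zeta\|_{L^2(\text{band})}\ls(L^{-1}+\rho/\varrho)|\Phi|_e+\|y_e\| .
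\end{equation}

\begin{lemm}\label{lem:open}
Opening a closed contact $e\in E_j$ changes the linear part of $\cJ_\sigma$ by
\[
c_eg_e(u)+O\big(L^{-20}c_0|\Phi|_e+c_j\varrho\ang W_{o_e}\big).
\]
It changes the Hessian at the origin by a form
\[
B_e(\Phi,\Psi)=\frac{4\pi}{\tau_e}\,w(\Phi)\cdot w(\Psi)+O\Big(L^{-1}|\Phi|_e|\Psi|_e'+L^{-1}|\Phi|_e'|\Psi|_e\Big).
\]
In particular $|B_e(\Phi,\Psi)|\ls L^{-1}|\Phi|_e|\Psi|_e$.
\end{lemm}

\begin{proof}
The mean curvature is $O(1)$ on the discs and on the neck. On the annuli it is $\mp c_e\beta\nu_e+O(1)$. These regions have area $O(\varrho^2)$, which gives the linear term in $(u,y)$. For the term in $W$, split $W$ into the radially parallel extension of $W(o_e)$ and a remainder $O(\varrho\ang W_{o_e})$. The first has tangential divergence $O(\varrho|W|)$. The second is paired with the mean curvature, whose integral is $O(c_j)$.

In the Hessian, a term containing $W$ is pointwise $O(\ang W|\zeta|)$, so it fits in the error. Replacing the metric by the Euclidean one, and flattening the annuli, costs $O(h^{1/5}|\Phi|_e'|\Psi|_e')$. It remains to compute $q_e(\xi,\xi')$, where $\xi'$ belongs to $\Psi$. Write $\xi=\xi_m+U^\perp+y$. We have
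\[
\nabla\xi_m=ds\otimes\big(w/\tau_e+\chi'(v-v_\pm)\big)+O\big((1+|s|)e^{-|s|}|m|/L\big),\qquad v-v_\pm\in P_\pm .
\]
Pairing $w/\tau_e$ with $\partial_s\xi'$ gives the main term of $B_e$. In the determinant, $\chi'(v-v_\pm)$ is paired with $(\partial_\theta\xi')^\top$. By \eqref{eq:gauge} and \eqref{eq:y}, this has norm $O((1+|s|)e^{-|s|}|\Psi|_e')$ on each band. So everything else involving $\xi_m$ is $O(L^{-1}|m||\Psi|_e')$.

The function $U_\pm$ takes values in $P_\pm^\perp$, is harmonic for $|s|>2$, and decays like $e^{|s|-\tau_e}$. Integration by parts gives
\[
q_e(U^\perp,\xi')=\int_{\varrho\text{-discs}}\ang{\nabla U,\nabla U'}+O(h^{1/5}|\Phi|_e'|\Psi|_e').
\]
Together with the first sum on the second line of $\cJ_\sigma$, this restores the Dirichlet form of $u$ on the discs. The term $q_e(y,y')$ is present whether or not $e$ is open.
\end{proof}

From now on the unknown is $\Phi=(\phi,y)$, where $\phi$ is a normal field on $\Sigma$. We set
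\[
\cA_\sigma(\Phi)=\cJ_\sigma(V+T\phi,\phi^\circ,y),\qquad \en\Phi^2=\en\phi^2+\sum_e\|y_e\|^2 .
\]
We identify $\Phi$ with the triple $(T\phi,\phi^\circ,y)$. Directions of variation are written $\Psi=(\psi,y')$. Proposition \ref{prop:sheets}(c) gives
\begin{equation}\label{eq:sums}
\sum_e|\Phi|_e^2\le L^{1+O(\ep)}\en\Phi^2,\qquad \sum_e|\Phi|_e'^2\le L^{O(\ep)}\en\Phi^2,\qquad \sum_{e\in E_2}|\Phi|_e^2\ls L\eta^d\en\Phi^2 .
\end{equation}
Put $N_\ell=N\ell^{n-2}\ge h^{-1/2}$. The Sobolev inequality on $M$ gives $\sup|T\phi|\ls N_\ell^{-1/2}\en\phi$. Hence
\begin{equation}\label{eq:local}
|\Phi|_e+\|\phi\|_{\infty,b}\ls(\log L)\en\Phi .
\end{equation}
Let $\sA$ be the Hessian of $\cA_\sigma$ at the origin when $V=0$ and all of $E_2$ is closed.

\begin{lemm}\label{lem:solve}
The inverse of $\sA$ is uniformly bounded for the norm $\en\cdot$. For every state, $d\cA_\sigma-\sA$ has Lipschitz constant $o(1)$. Consequently $\cA_\sigma$ has a unique critical point $\Phi(\sigma)$. It depends continuously on $(p,V)$, and $\en{\Phi(\sigma)}\le h^{-C}$.
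\end{lemm}

\begin{proof}
On $\Sigma$, the second derivative of the area of \eqref{eq:map} is $q(W+u,W+u)-2\int H\cdot\nabla_uW$. So by Lemma \ref{lem:open} and \eqref{eq:sums}, $\sA$ differs by $o(1)$ from the direct sum of the forms $q_e$ and
\[
\sA_0(\phi,\psi)=q(\widehat\phi,\widehat\psi)+N\ang{\pr T\phi,T\psi}+\sum_{e\in E}\frac{4\pi}{\tau_e}w(\phi)\cdot w(\psi).
\]
By Lemma \ref{lem:neck} it is enough to invert $\sA_0$. We have $g_e(\phi)=2\nu_e\cdot w(\phi)+O(|\phi|_e')$. So \eqref{eq:P2} and \eqref{eq:q} give
\[
\en\phi^2\ls\sA_0(\phi,\phi)+CN\|T\phi\|_{L^2}^2 .
\]
Suppose that along a sequence $h\to0$ we have $\en\phi^2=N$ while $\sA_0(\phi,\cdot)$ has norm $o(N^{1/2})$. Then a subsequence of $T\phi$ converges weakly in $H^1$ to some $W\ne0$. Let $Y$ be a smooth vector field and take $\psi=Y^\perp$. Then $\en\psi^2\ls N$, $T\psi=Y+O(\ell)$ and $w(\psi)=O(\varrho)$. By \eqref{eq:q} and \eqref{eq:sample},
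\[
N^{-1}\sA_0(\phi,\psi)=N^{-1}q(T\phi,Y)+\ang{\pr T\phi,Y}+o(1)\longrightarrow\cQ^+(W,Y).
\]
Thus $\cQ^+(W,\cdot)=0$, a contradiction.

By \eqref{eq:sums}, the sum of the forms $B_e$ over the open $e\in E_2$ has norm $O(\eta^d)$. By \eqref{eq:trunc} and \eqref{eq:sums}, the Hessian of $\int(\widetilde J-J_2)$ has norm at most $L^{-\delta+O(\ep)}$ at every point. The contraction principle finishes the proof.
\end{proof}

\subsection{Critical points with small displacement}
For the critical point $\Phi(\sigma)=(\phi,y)$, write $Z(\sigma)=\|\phi\|_{\infty,b}$.

\begin{lemm}\label{lem:reg}
Suppose $Z(\sigma)\le2R$. Then $|\Phi|_e\ls R\log L$ for all $e$. The field $\xi$ is of class $W^{2,4}$, and $|\xi|\le L^\ep R$ and $|\zeta|\le\omega/2$ everywhere.
\end{lemm}

\begin{proof}
If $e$ is not open, then $y_e=0$. If $e$ is open, vary $y_e$. Lemmas \ref{lem:neck} and \ref{lem:open}, with \eqref{eq:trunc} and \eqref{eq:band}, give
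\begin{equation}\label{eq:ye}
\|y_e\|\ls L^{-20}c_0+L^{-1}|\Phi|_e+L^{-\delta}\|y_e\| .
\end{equation}
Hence $|\Phi|_e\ls R\log L$ and $\|y_e\|\ls L^{-1}R\log L$. Variations of $\phi$ inside the $\varrho$-discs of an open contact do not change $T\phi$. They show that $u=\phi^\circ$ is harmonic there. So the second line of $\cJ_\sigma$ has zero derivative at the critical point.

The remaining equations say that $\partial_y\cJ_\sigma=0$ and
\[
\partial_u\cJ_\sigma(\psi)=\Lambda(T\psi),\qquad\text{where }\Lambda(W')=\partial_u\cJ_\sigma(W'^\perp)-\partial_W\cJ_\sigma(W').
\]
By \eqref{eq:gauge}, $\xi^\perp$ is therefore a weak solution on $S_\sigma$ of the Euler--Lagrange system of $\widetilde J$, with the following inhomogeneous terms.
\begin{itemize}
\item The mean curvature of $S_\sigma$ and the virtual forces. These are $O(c_1/\varrho^2)$ on the annuli and $O(1)$ elsewhere.
\item The functional $\Lambda\circ T$, which is a function supported in $\Sigma'$. The bounds on $Z$ and $V$ give $|\Lambda(\vartheta_oY_o)|\le L^{20}N\ell^n\sup|Y_o|$. So this function is $O(L^{20})$.
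\item On $\{|s|\le1\}$ in each neck, the normal part of a constant vector, which is the multiplier for $v(\cdot)$. Testing the system bounds it in terms of the local norm of $\zeta$.
\end{itemize}
Cover $S_\sigma$ by \emph{cells}: bands on the necks, and discs of size $\rho=\varrho$ elsewhere. Rescale a cell to unit size. The system is then in divergence form, and it differs from a linear system with the Laplacian as principal part by terms with small Lipschitz constant. Difference quotients and Meyers' estimate \cite{Me} give a $W^{2,4}$ bound, and hence a bound for $\sup|\nabla\xi|$. On a band, the tangential part of $\xi$ and the curvature of the neck contribute $O(L^{-1}|\Phi|_e+\|y_e\|)$ to $\rho\sup|\nabla\xi|$, by \eqref{eq:y}. With \eqref{eq:band} we obtain
\[
|\nabla\xi|\ls\frac R\varrho\quad\text{off the necks},\qquad |\nabla\xi|\ls\frac R\varrho+\frac{R\log L}{L\rho}\quad\text{on the necks}.
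\]
The means of $u$ over discs of radius $\varrho$ are $O(R\log L)$. Integrating the gradient bounds gives $|\xi|\ls R\log L$. Finally $\ang W+|\xi|/b+R/\varrho\le h^{1/2}L^C$, so $|\zeta|=o(\omega)$.
\end{proof}

Define a functional $\mathbf r_\sigma$ by writing the equation $d\cA_\sigma(\Phi(\sigma))=0$ as
\begin{equation}\label{eq:EL}
\sA\Phi(\sigma)-H+\sum_e\sigma_ec_eg_e+\cL V+\mathbf r_\sigma=0 .
\end{equation}

\begin{lemm}\label{lem:rem}
Suppose that $Z(\sigma)\le R$, or that no contact of $E_2$ is open. Then $\|\mathbf r_\sigma(\cdot,0)\|_{b_2}\ls L^{-\delta}\kappa_2$, and the restriction of $\mathbf r_\sigma$ to each $\cY_e$ has norm $O(R_1)$.
\end{lemm}

\begin{proof}
By \eqref{eq:rules} and Proposition \ref{prop:sheets}(c),
\begin{equation}\label{eq:necksum}
|f(\psi)|\le m\sum_{e\in E_j}c_j|\psi|_e\quad\Longrightarrow\quad\|f\|_{b_2}\ls m\kappa_j\log L .
\end{equation}
The functional $\mathbf r_\sigma$ has four kinds of terms.

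First, there are the errors in the linear part of Lemma \ref{lem:open}, the differences $c_eg_e(\psi^\circ-\psi)$, and the terms $B_e((V,0,0),\Psi)$. At each contact they are $O(L^{-20}c_0|\Psi|_e+c_1\varrho\ang{T\psi}_{o_e})$. By \eqref{eq:necksum} and \eqref{eq:rules}, their sum has norm $O(L^{-10})$.

Second, there are $-\int H\cdot\nabla_{\psi^\circ}V$ and the derivative of $\int(\widetilde J-J_2)$ off the necks. By \eqref{eq:trunc} and \eqref{eq:rules}, they have norm $O(L^3\lambda+h^{2/3}/b)$.

Third, by \eqref{eq:trunc} and \eqref{eq:band}, the derivative of $\int(\widetilde J-J_2)$ on a neck is bounded by a constant times
\[
\frac{R_1^2}{t_e}\big(L^{-1}|\Psi|_e+\|y'_e\|\big)+h^{2/3}\varrho|\Psi|_e .
\]
So \eqref{eq:necksum} applies with $m=L^{-2}$ for $j=0,1$ and with $m=L^{-1}$ for $j=2$.

Fourth, there are the terms $B_e(\Phi,\Psi)$ for open $e\in E_2$. If any is present, then $Z(\sigma)\le R$, and it is $O(L^{-1}R\log L)|\Psi|_e$. By \eqref{eq:scales}, we can apply \eqref{eq:necksum} with $m\ls L^{-3\delta/2}\log L$.

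The bound on $\cY_e$ can be read off from the same list.
\end{proof}

\subsection{Changing one contact}
The next lemma is the source of concentration.

\begin{lemm}\label{lem:infl}
Suppose $Z(\sigma)\le R$. For each $e\in E_2$ let $\sigma^e$ be a state that differs from $\sigma$ at most at $e$, and write $\dot\Phi_e=(\dot\phi_e,\dot y_e)=\Phi(\sigma^e)-\Phi(\sigma)$. Then $\|\dot\phi_e\|_{\infty,b}\le L^\ep c_2$, and
\[
\mathsf X^2:=\max_Q\sum_{e\in E_2}|\dot\phi_e|_Q^2\le L^{-1-\delta}R^2,
\]
where $Q$ ranges over the discs of radius $b$.
\end{lemm}

\begin{proof}
\emph{Step 1: the source.} Let $\mathbf s_e=d\cA_{\sigma^e}-d\cA_\sigma$. At any $\Phi$ with $|\Phi|_e\ls R\log L$, the estimates in Lemmas \ref{lem:open} and \ref{lem:rem} give
\begin{equation}\label{eq:source}
|\mathbf s_e(\Psi)|\ls c_2|\Psi|_e .
\end{equation}
Apply this at $\Phi(\sigma)$. Lemma \ref{lem:solve} and \eqref{eq:local} give $\en{\dot\Phi_e}\ls c_2\log L$, and the first assertion follows. In particular $Z(\sigma^e)\le2R$, so \eqref{eq:source} also holds at $\Phi(\sigma^e)$. Let $\sA_\sigma$ be the Hessian of $\cA_\sigma$ at $\Phi(\sigma)$. Then
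\begin{equation}\label{eq:diff}
\sA_\sigma\dot\Phi_e=-\mathbf s_e-\mathbf n_e,\qquad |\mathbf n_e(\Psi)|\ls\int_{S_\sigma}\min\big(\omega|\dot\zeta_e|,|\dot\zeta_e|^2\big)|\zeta_\Psi| .
\end{equation}
The part of $\mathbf n_e$ coming from the neck and the $4\varrho$-discs of $e$ itself obeys the bound \eqref{eq:source}. We move it into $\mathbf s_e$.

\emph{Step 2: local estimates.} Let $e'\ne e$ be open. Subtract the two equations for $y_{e'}$. As in \eqref{eq:ye}, the $\cY_{e'}$ component of $\dot\Phi_e$ has norm $O(L^{-1}|\dot\Phi_e|_{e'})$. Since $T$ is a local average, it follows that
\begin{equation}\label{eq:row}
\sum_{e\ne e'}|\dot\Phi_e|_{e'}^2\ls(\log L)^2\mathsf X^2 .
\end{equation}
For a disc $Q\subset\Sigma$, let $d_Q(e)$ be the sum of four quantities:
\begin{itemize}
\item the norm in $L^2(Q)$ of $(\dot\phi_e^\circ/b,\nabla\dot\phi_e^\circ,T\dot\phi_e)$;
\item the mean of the same norm over all discs within $10\ell$ of $Q$;
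\item $b\|T\dot\phi_e\|_{L^2(M)}$;
\item $c_2/N_\ell$, if $e$ is within $10\ell$ of $Q$.
\end{itemize}
Then
\begin{equation}\label{eq:dQ}
\sum_ed_Q(e)^2\ls\mathsf X^2+c_2^2,\qquad \sum_Qd_Q(e)^2\le L^Cc_2^2 .
\end{equation}
Away from $e$, subtract the two elliptic systems from the proof of Lemma \ref{lem:reg}. On $Q$, the functions $\Lambda\circ T$ differ by at most $L^Ch^{-1}d_Q(e)$. Apply Meyers' estimate and \eqref{eq:band} on a cell of size $\rho$. They bound $\rho^{1/2}\|\dot\zeta_e\|_{L^4}$ by $C(L^{-1}+\rho/\varrho)|\dot\Phi_e|_{e'}$ on the neck $e'$. On the other cells they bound it by $L^C$ times a sum of boundedly many $d_Q(e)$. By H\"older's inequality,
\begin{equation}\label{eq:cubic}
|\mathbf n_e(\Psi)|\ls\frac1{c_2L^2}\sum_{e'\ne e}|\dot\Phi_e|_{e'}^2|\Psi|_{e'}+\frac{L^C}\ell\sum_Qd_Q(e)^2\,\Psi_Q,\qquad\text{where }\sum_Q\Psi_Q^2\le L^C\en\Psi^2 .
\end{equation}

\emph{Step 3: local means.} Fix a small constant $\tau$. Let $l$ be a component of the mean over a disc of radius $\tau b$ in a sheet. By Lemma \ref{lem:solve} and \eqref{eq:local}, $\Psi=\sA_\sigma^{-1}l$ has $\en\Psi\ls\log L$. By \eqref{eq:diff}, $l(\dot\phi_e)=-\mathbf s_e(\Psi)-\mathbf n_e(\Psi)$. From \eqref{eq:source} and \eqref{eq:sums},
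\[
\sum_e\mathbf s_e(\Psi)^2\ls(\log L)^2L\eta^dc_2^2 .
\]
A nonnegative matrix whose row sums are at most $A$ and whose column sums are at most $B$ has operator norm at most $\sqrt{AB}$. Apply this to the matrices $|\dot\Phi_e|_{e'}^2$ and $d_Q(e)^2$ in \eqref{eq:cubic}, using \eqref{eq:sums}, \eqref{eq:row} and \eqref{eq:dQ}. We get $\sum_e\mathbf n_e(\Psi)^2\le L^{-2+O(\ep)}(\mathsf X^2+c_2^2)$. Therefore
\[
\sum_el(\dot\phi_e)^2\le L^{1+O(\ep)}\eta^dc_2^2+o(1)\mathsf X^2 .
\]
The Poincar\'e inequality on discs of radius $\tau b$ now gives
\begin{equation}\label{eq:L2}
\sum_eb^{-2}\int_{2Q}|\dot\phi_e|^2\le L^{1+O(\ep)}\eta^dc_2^2+(C\tau^2+o(1))\mathsf X^2 .
\end{equation}

\emph{Step 4: gradients.} Test the difference of the two equations with $(\psi,0)$, where $\psi=\vartheta^2\dot\phi_e$ and $\vartheta$ is a cutoff between $Q$ and $2Q$. The leading term is $\cD\dot\phi_e(\psi)$. Divide each remaining term by $|\psi|_{2Q}$, square it, and sum over $e$.

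The other sheet terms carry a positive power of $h$, by \eqref{eq:q} and \eqref{eq:trunc}. A neck $e'\ne e$ contributes $O(L^{-1}|\dot\Phi_e|_{e'}|\psi|_{e'})$. There are $L^{O(\ep)}$ necks on $3Q$. The others see $\psi$ only through $T\psi=O(L^{-1+\ep}N_\ell^{-1}|\psi|_{2Q})$, and only $L^{1+O(\ep)}N_\ell$ of them lie near its support. By \eqref{eq:row}, all these terms contribute $o(1)\mathsf X^2$. The same count shows that the sources $\mathbf s_e$ contribute $L^{O(\ep)}c_2^2$.

The resulting Caccioppoli inequality, combined with \eqref{eq:L2}, is
\[
\mathsf X^2\le L^{1+O(\ep)}\eta^dc_2^2+(C\tau^2+o(1))\mathsf X^2 .
\]
Take $\tau$ small and use the last inequality in \eqref{eq:scales}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Concentration}
Let $s\in[0,1]$. Choose $\sigma$ at random by making each $e\in E_2$, independently, open, closed or virtual with probabilities $sp_e$, $s(1-p_e)$ and $1-s$. Then $\EE\sigma_e=p_e$ for every $s$. Write $\overline\Phi=(\overline\phi,\overline y)=\EE\Phi(\sigma)$ and $z=\EE\min(Z,R/2)$.

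\begin{lemm}\label{lem:conc}
If $z\le R/4$, then $\PP(Z\ge R/2)\le\exp(-L^{1+\delta}/32)$, and
\[
z\le\|\overline\phi\|_{\infty,b}+CL^{-\delta/2}R .
\]
\end{lemm}

\begin{proof}
For a function $F$ of $\sigma$, let $F_e$ be its minimum over the three states at $e$, and put $\Gamma(F)=\sum_e(F-F_e)^2$. We use the modified logarithmic Sobolev inequality
\[
\mathrm{Ent}(e^{tF})\le\tfrac12t^2\,\EE\big(\Gamma(F)e^{tF}\big),\qquad t>0,
\]
and its consequence that $\PP(F\ge\EE F+r)\le e^{-r^2/2v}$ when $\Gamma(F)\le v$ everywhere \cite[Theorems 6.6 and 6.7]{BLM}. Put $v=L^{-1-\delta}R^2$.

Take $F=\min(Z,R/2)$. If $\Gamma(F)(\sigma)\ne0$, then some neighbor of $\sigma$ has $Z<R/2$. So $Z(\sigma)\le R$ by Lemma \ref{lem:infl}. Apply that lemma at a disc where $Z(\sigma)$ is attained. It gives $\Gamma(F)\le v$, and the first assertion follows.

Now take $F=F_Q=\min(|\phi-\overline\phi|_Q,R)$. Then $\Gamma(F_Q)\le v$ when $Z\le R$, and $\Gamma(F_Q)\le h^{-C}$ always. The Efron--Stein inequality \cite[Theorem 3.1]{BLM}, applied to the coordinates of $\phi|_Q$, gives $\EE F_Q\ls\sqrt v$. Let $t\le\sqrt{L/v}$. Then $tR\le L^{1+\delta/2}$, so $h^{-C}e^{tR}\,\PP(Z>R)\le v$. Hence $\mathrm{Ent}(e^{tF_Q})\le t^2v\,\EE e^{tF_Q}$. Integration in $t$ gives $\log\EE e^{t(F_Q-\EE F_Q)}\le t^2v$. There are at most $h^{-C}$ discs, so the choice $t=\sqrt{L/v}$ yields $\EE\max_QF_Q\ls\sqrt{Lv}=L^{-\delta/2}R$.
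\end{proof}

\subsection{Choosing the probabilities}

\begin{prop}\label{prop:state}
For some $V$ with $\ang V\le2L^3\lambda$, there is a state $\sigma$ with no virtual contacts and $Z(\sigma)\le R$.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the set of quadruples $(p,V_2,u_2,s)$ with
\[
p\in[0,1]^{E_2},\qquad V_2\in\cV_2,\quad \ang{V_2}\le L^2\lambda,\qquad \|u_2\|_{\infty,b}\le c_0,\qquad s\in[0,1].
\]
It is convex, and compact when $u_2$ is given the weak $H^1$ topology. For a point of $\mathcal C$, consider the random state above with $V=V_1+V_2$. Our aim is to make $\overline\phi$ equal to $\phi_*=u_1+u_2$.

Put $\mathbf r=\EE\,\mathbf r_\sigma$. The restriction of $\sA$ to $\bigoplus\cY_e$ is block diagonal, with uniformly invertible blocks. So there is a unique $y_*$ such that, for $\Phi_*=(\phi_*,y_*)$, the functional $\sA\Phi_*+\mathbf r$ vanishes on $\bigoplus\cY_e$. Define the force
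\[
f=(\sA\Phi_*-\cD\phi_*)+f_*+\mathbf r .
\]
Take the expectation of \eqref{eq:EL} and use the definition of $f_*$. This gives
\begin{equation}\label{eq:mean}
\sA(\Phi_*-\overline\Phi)=f+\sum_{e\in E_2}p_ec_eg_e+\cD u_2+\cL V_2 .
\end{equation}
We can write $f=f'(u_2)+f''(p,V_2,s)$, where $f'$ is linear and $f''$ is continuous. Put $m=L^{-\ep}\kappa_2$. We claim that $\|f'\|_{b_2}\le m/2$ always, and that
\begin{equation}\label{eq:claim}
\|f''\|_{b_2}\le m/2\qquad\text{if }s=0\text{ or }z\le R/4 .
\end{equation}

In either case of \eqref{eq:claim}, Lemmas \ref{lem:rem} and \ref{lem:conc} show that $\mathbf r$ satisfies the bounds in Lemma \ref{lem:rem}. The exceptional states contribute only $h^{-C}\exp(-L^{1+\delta}/32)$. Since $\|\phi_*\|_{\infty,b}\le L^{O(\ep)}c_0$ and $R_1\le c_0$, we get $|\Phi_*|_e\le L^{O(\ep)}c_0$. By \eqref{eq:necksum}, the terms $B_e$ in $\sA\Phi_*$ then have total norm $L^{-1+O(\ep)}$. By \eqref{eq:q}, the sheet terms in $\sA\Phi_*-\cD\phi_*$ are bounded by $\ell\|\psi\|_{1,b}$. So they have norm $O(L^{-10})$, by \eqref{eq:rules}. Together with Proposition \ref{prop:skeleton}, this gives
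\[
\|f''\|_{b_2}\ls L^{-1+O(\ep)}+L^{-\delta}\kappa_2=o(m).
\]
The same estimates without $\mathbf r$ and $f_*$ bound $f'$. This proves the claim.

Let $\widetilde f=f'+\min\big(1,m/(2\|f''\|_{b_2})\big)f''$, so that $\|\widetilde f\|_{b_2}\le m$ on all of $\mathcal C$. Let $\widetilde s$ be a continuous function of $z$ with values in $[0,1]$, equal to $1$ for $z\le R/8$ and to $0$ for $z\ge R/4$. To a point of $\mathcal C$ assign the set of all $(\widetilde p,\widetilde V,\widetilde u,\widetilde s)\in\mathcal C$ with this value of $\widetilde s$ and with
\[
\widetilde f+\sum_{e\in E_2}\widetilde p_ec_eg_e+\cD\widetilde u+\cL\widetilde V=0 .
\]
This set is convex. It is nonempty by Lemma \ref{lem:flow} with $j=2$, because $L^\ep b_2^2m=L^\ep c_2\le c_0$. The assignment has closed graph. A self-correspondence of a compact convex set in a locally convex space with these properties has a fixed point, by the Kakutani--Fan--Glicksberg theorem \cite{Gl}.

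At a fixed point, either $s=0$ or $z<R/4$. So $\widetilde f=f$ by \eqref{eq:claim}, and \eqref{eq:mean} gives $\overline\phi=\phi_*$. In particular $\|\overline\phi\|_{\infty,b}=o(R)$. If $s=0$, then $\sigma$ is deterministic and $z=o(R)$. If $z<R/4$, then $z=o(R)$ by Lemma \ref{lem:conc}. In both cases $s=\widetilde s=1$. Hence almost surely no contact is virtual, and $Z<R/2$ with positive probability.
\end{proof}

\subsection{Minimality and embeddedness}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $V$ and $\sigma$ from Proposition \ref{prop:state}. Let $F:S_\sigma\to M$ be the map \eqref{eq:map} at the critical point, where $W=V+T\phi$. The surface $S_\sigma$ is closed and oriented. It is connected by Proposition \ref{prop:sheets}(e). By Lemma \ref{lem:reg}, $F$ is a $W^{2,4}$ immersion and the truncation is inactive.

\emph{Minimality.} Let $H_F$ be the mean curvature of $F$. For a direction $\Psi=(\psi,y')$, let $\dot F$ be the resulting velocity of $F$. Criticality says that
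\begin{equation}\label{eq:final}
\int H_F\cdot\dot F=N\ang{\pr W,T\psi}_{L^2}.
\end{equation}
Given a smooth normal field $U$ on $S_\sigma$, there is a direction with $(\xi_\Psi+T\psi)^\perp=U$. Indeed, we must take $\psi=U$ on $\Sigma'$. This determines $T\psi$, and we then solve for the remaining variables near each contact. By \eqref{eq:gauge}, $\sup(|\xi_\Psi|+|T\psi|)\ls\sup|U|$. Since $F$ is $C^1$-close to the inclusion, the map $U\mapsto\dot F^\perp$ is within $o(1)$ of the identity in the supremum norm. So it extends to an isomorphism between the spaces of continuous normal fields, and \eqref{eq:final} extends with it.

Choose $U$ so that $\dot F^\perp=K^\perp$, where $K=\pr W$. The left side of \eqref{eq:final} vanishes, since $K$ is Killing. Also $T\psi=K+o(1)\sup|K|$. Therefore $K=0$. Now \eqref{eq:final} gives $H_F=0$, and the image is smooth by elliptic regularity.

\emph{Embeddedness.} Opening a contact moves no point farther than $Ch_1\ll a_1$ from its $2\varrho$-discs. By Proposition \ref{prop:sheets}(b), the modified region is then at distance more than $a$ from all third sheets and from all other modified regions. Near a single neck, intrinsic and extrinsic distances are uniformly comparable, because the model catenoids form a compact family of embedded surfaces with transverse ends. So any two points of $S_\sigma$ at distance less than $a$ in $M$ have comparable intrinsic distance.

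Suppose two points have the same image under $\exp\xi$. Their distance is at most $2L^\ep R<a$. Since $|\nabla\xi|=o(1)$, they coincide. The map $\Exp_W$ is a diffeomorphism. Hence $F$ is an embedding.

\emph{Equidistribution.} The modified regions make up a fraction $O(K_1\varrho^2)=o(1)$ of the area. So by \eqref{eq:sample}, the varifolds $N^{-1}F(S_\sigma)$ converge to $\mu$ as $h\to0$. In particular their areas tend to infinity. Let $\tau\to0$ in Proposition \ref{prop:cloud} and take a diagonal sequence.
\end{proof}

\appendix

\section{Construction of the sheets}\label{app:sheets}

Here we construct the sheets and prove parts (a), (b) and (c) of Proposition \ref{prop:sheets}. In the appendices, $x,y,z$ label sheets. An event is \emph{likely} if its probability tends to $1$ as $h\to0$. Union bounds over sheets, balls and discs involve at most $h^{-C}$ cases.

We use the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}. It says that finitely many events $A$, determined by independent variables, can all be avoided if there are weights $w_A\in(0,1)$ with $\PP(A)\le w_A\prod(1-w_B)$. The product is over the other events $B$ that share a variable with $A$.

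\subsection{Random spheres and their perturbations}
Choose $\theta_1,\dots,\theta_N\in\Theta$ independently, and let $S_x=\iota_{\theta_x}(S)$ be the \emph{base spheres}. The density of $\mu$ is bounded above and below, and the spheres have bounded curvature. So a base sphere meets a given ball of radius $\rho$ with probability $\asymp\rho^{n-2}$. It meets two such balls at distance $\rho'\in[\rho,\sqrt\rho]$ with probability
\begin{equation}\label{eq:two}
\ls\rho^{n-2}(\rho/\rho')^{n-2}.
\end{equation}

To \emph{shake} a sphere with amplitude $A$, take a partition of unity $\vartheta_i$ on $S$ at scale $\sqrt A$. Take independent vectors $\mathbf w_i$, uniform in the ball of radius $A$ in $\RR^n$. Add $\sum\vartheta_i(w)\mathbf w_i$ to the point $w\in S$ before applying $\iota_{\theta_x}$. This changes tangent planes by $O(\sqrt A)$ and keeps the curvature bounded. The sheets will be the base spheres, shaken first with amplitude $a_1$ and then with amplitude $a_2$. Call two sets \emph{near} if their distance is at most $C_1a_1$. Here $C_1\ge10$ is so large that the two shakes together move no point by more than $C_1a_1/10$.

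\begin{proof}[Proof of Proposition \ref{prop:sheets}(a)]
We show that it is likely that (a) holds for all outcomes of the shakes. The geometric bounds are clear, since $a_2\ge b^2$. The count of sheets in balls follows from Chernoff's inequality.

Partition $G$ into cells of size $h^{0.55}$ along $M$ and $h^\gamma$ along the fibers. By Bernstein's inequality, it is likely that the area of the base spheres in each cell is within relative error $h^{0.1}$ of its mean. This gives \eqref{eq:sample}, and the shakes add a smaller error.

For \eqref{eq:stress}, let $Y_\ell$ be a mollification of $Y$ at scale $\ell$. Replacing $Y$ by $Y_\ell$ costs $C\ell N\|Y\|_\sharp$. In the formula $\int H\cdot Y_\ell=-\int\mathrm{div}_\Sigma Y_\ell$, replacing the sheets by the base spheres costs $C(\sqrt{a_1}+a_1/\ell)N\|Y\|_\sharp\ls L^5\ell N\|Y\|_\sharp$. Now work in finitely many charts. The integral of the mean curvature of a base sphere over a dyadic cube has mean zero, because $\mu$ is stationary. So it is likely that, for every cube of side $\rho\ge\ell$, the sum of these integrals is
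\[
O\big(\rho^2(LN\rho^{n-2})^{1/2}\big)\le N\rho^n(\ell/\rho)^{3/2}.
\]
Expand $Y_\ell$ in differences of dyadic averages. The difference at scale $\rho$ has $L^1$ norm $O(\rho\|Y\|_\sharp)$. Summing over $\rho$ gives $C\ell N\|Y\|_\sharp$.
\end{proof}

\begin{lemm}\label{lem:shake}
Let $s\le A$. Fix a disc of radius $O(\sqrt A)$ in a surface of bounded curvature. A sphere shaken with amplitude $A$ passes within $s$ of this disc with probability $O((s/A)^d)$.
\end{lemm}

\begin{proof}
Pairs of nearby points, one on each surface, are parametrized by a box of side $O(\sqrt A)$ in $\RR^4$. For every outcome, their difference is a fixed affine map plus a map of size $O(A)$ with Lipschitz constant $O(\sqrt A)$. Use singular axes for the affine map, with singular values $s_i$. The relevant pairs lie in a box with sides $O(\min(\sqrt A,A/s_i))$. Divide each side into $\lceil A/s\rceil$ parts. On each piece the difference varies by $O(s)$. At the center of a piece, the difference has density $O(A^{-n})$. The total probability is therefore $O((A/s)^4(s/A)^n)$.
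\end{proof}

Fix $x$ and a ball of radius $5\ell$. Call $y$ a \emph{potential partner} if $S_y$ is near a point $p$ of $S_x$ in the ball, with both principal angles at least $\alpha_0/2$ there. The point $p$ is determined up to $O(a_1)$. Say that a third sphere $z$ \emph{spoils} $y$ if $S_z$ is near $(S_x\cup S_y)\cap B(p,20\varrho)$.

\begin{lemm}\label{lem:spoil}
It is likely that, for all $x$ and all balls in a net, at most $L^3$ potential partners are spoiled.
\end{lemm}

\begin{proof}
First we exclude near tangencies. Suppose two base spheres have points within $h^{1-\gamma}$ of each other whose tangent planes are within $h^{1/2-3\gamma}$. Cover one sphere by $O(h^{-1})$ discs of radius $\ell$ and compare at their centers. The expected number of such pairs is at most
\[
CN^2h^{-1}h^{(1-3\gamma)(n-2)}h^{(1-6\gamma)(n-2)}\ls L^2h^{1-9\gamma(n-2)}=o(1).
\]
If $S_x$ and $S_z$ have no such points, then the points of $S_x$ in the ball that are within $h^{1-\gamma}$ of $S_z$ lie in a strip of width $O(h^{1/2+2\gamma})$.

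Fix such $x$ and $z$. The expected number of potential partners whose point $p$ is within $30\varrho$ of the strip is $O(Na_1^d\varrho\ell)=o(1)$. Any other partner spoiled by $z$ is near a point of $S_z$ at distance between $h^{1-\gamma}$ and $30\varrho$ from $p$. Cover both spheres by balls of radius $a_1$ and apply \eqref{eq:two}. The expected number of these partners is $O(Na_1^d\ell^2(a_1/h^{1-\gamma})^d)=o(1)$. So $z$ spoils $L$ or more partners with probability at most $1/\lfloor L\rfloor!$.

For fixed $x$, the expected number of pairs $(y,z)$ in which $z$ spoils $y$ is $O(N^2a_1^{2d}\ell^2\varrho^2)=o(1)$. So there are $L$ disjoint such pairs with probability at most $1/\lfloor L\rfloor!$. Both probabilities are smaller than any power of $h$. Outside these events, take a maximal disjoint family of pairs. Every spoiled partner belongs to it or is spoiled by one of its members. This leaves at most $2L+2L^2$ spoiled partners.
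\end{proof}

\subsection{Local statistics}
Consider the spheres after the first shake. Call a contact between $x$ and $y$ \emph{isolated} if no third base sphere is near $(S_x\cup S_y)\cap B(o_e,10\varrho)$. Let $E_j$ be the set of isolated contacts with gap in $(h_j,2h_j)$ and principal angles in $(\alpha_0,2\alpha_0)$. We call a pair of oriented planes \emph{admissible} if they are nearly opposite with angles in this range.

Let $(j,r)$ be one of $(0,b)$, $(0,\ell)$, $(1,b)$, $(2,b_2)$, and let $o$ be a point of the net at scale $r$. Rescale normal coordinates at $o$ by $1/r$. Let $X$ be the set of $x$ whose base sphere meets $B(o,r)$. Put
\[
N_o=\EE|X|\asymp Nr^{n-2}\ge h^{-1/3},\qquad D=K_jr^2\in[L^\ep,2L].
\]
Note that $(h_j/r)^d\asymp D/N_o$. Let $\mathbb A$ be the space of oriented affine $2$-planes meeting the unit ball. For $x\in X$, let $\Pi_x\in\mathbb A$ be the tangent plane of $S_x$ at its point nearest to $o$. For $x,y\in X$, write $x\sim y$ if they have a contact in $B(o,3r)$, isolated or not, with admissible planes and gap in $(h_j,2h_j)$. There is at most one such contact. Its \emph{mark} is $(\Pi_y,p,\nu_{xy})$, where $p$ is its position and $\nu_{xy}$ is its direction from $x$ to $y$.

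Let $\EE_y$ and $\PP_y$ refer to an independent shaken sphere conditioned to lie in $X$. Condition on its shake and on the point $w\in S$ that is mapped nearest to $o$. By Proposition \ref{prop:cloud}(a), $\Pi_y$ is then part of a local coordinate system for $\theta_y$. Condition on the other coordinates too. Then $\Pi_y$ has a bounded density, which is asymptotically a continuous function of its direction. The rescaled sphere is a graph over $\Pi_y$ of size $O(h^{1/3})$ in $C^2$, jointly in the point and in $\Pi_y$.

A variation of an affine plane can have any prescribed normal components at two distinct points. So the gap vector from a given sheet is a submersive function of $\Pi_y$. The same holds for the pair of gap vectors from two sheets, when the contact points are distinct. The coarea formula gives the following three facts.

\begin{enumerate}
\item[(L1)] For every shaken sphere $x\in X$ and every continuous function $F$ of the mark, uniformly in $x$,
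\[
N_o\,\EE_y(\mathbf 1_{x\sim y}F)=D\Big(\int F\,d\kappa_{\Pi_x}+o(1)\Big).
\]
The measure $\kappa_\Pi$ lives on the triples $(\Pi',p,\nu)$ for which $\Pi'\in\mathbb A$ is admissible with $\Pi$, the planes meet at $p$ with $|p|<3$, and $\nu$ is a common unit normal. Its density is continuous, bounded above and below, and even in $\nu$.

\item[(L2)] The $\PP_y$-probability that $x\sim y$ and $x'\sim y$, with contact points at rescaled distance at least $\varrho/r$, is at most
\[
C(D/N_o)^2\iint_{|p-p'|\ge\varrho/2r}|p-p'|^{2-n}\,dp\,dp' .
\]
The integral is over the two rescaled sheets in the ball of radius $4$.

\item[(L3)] Let $k_h(x,x')=(N_o/D)^2\,\EE_y\big(\mathbf 1_{x\sim y}\mathbf 1_{x'\sim y}(\nu_{xy}\cdot\nu_{x'y})\,\nu_{xy}\otimes\nu_{x'y}\big)$. For each $\tau>0$ there is a bounded continuous kernel $k_\tau$ on $\mathbb A\times\mathbb A$ such that $\EE|k_h(x,x')-k_\tau(\Pi_x,\Pi_{x'})|\le\tau^2$ for independent $x,x'$ and small $h$.
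\end{enumerate}

For (L2), the Jacobian of the normal displacements at $p$ and $p'$ is at least a constant times $|p-p'|^{n-2}$. This survives the $O(h^{1/3})$ perturbation, since $\varrho/r\ge L^{-C}$. For (L3), apply (L1) with $y$ fixed. It shows that pairs of contacts within distance $\rho$ of each other contribute $O(\rho^2)$ to $\EE|k_h|$. The rest of $k_h$ is bounded, and it converges to a function of $(\Pi_x,\Pi_{x'})$ almost everywhere.

For vectors $f=(f_x)_{x\in X}$, define
\[
\sM f(y)=D^{-1}\sum_{x\sim y}(\nu_{xy}\cdot f_x)\,\nu_{xy}.
\]

\begin{prop}\label{prop:graph}
The base spheres and the first shake can be chosen so that the following hold as $h\to0$, uniformly in $(j,r,o)$.
\begin{enumerate}
\item[(G1)] The planes $\Pi_x$ equidistribute with respect to a smooth positive density on $\mathbb A$. For each $x\in X$, the marks of the edges at $x$, with weight $1/D$, approach $\kappa_{\Pi_x}$ weakly. So do the marks of the isolated edges.
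\item[(G2)] For each $\tau>0$ there is $\alpha>0$ with the following property. If $U\subset X$ and $|U|\le\alpha N_o$, then at most $\tau|U|$ sheets have $\tau D$ or more isolated edges to $U$.
\item[(G3)] If $|f_x|\le1$ and $N_o^{-1}\sum f_x\delta_{\Pi_x}\to0$ weakly, then $\sum_{y\in X}|\sM f(y)|=o(N_o)$.
\item[(G4)] At most $CL^\ep$ sheets pass within $C_1a_2$ of any disc of radius $\sqrt{a_2}$ in a sheet.
\end{enumerate}
\end{prop}

\begin{proof}
By a diagonal argument, we may fix a tolerance and finitely many test functions. The first statement in (G1) is likely by Chernoff's inequality. So is the statement that at most $L^C$ base spheres are near any disc of radius $L^3\ell$ in a base sphere.

\emph{Step 1: small events.} A \emph{small event} is the failure of (G1) for one sheet and one test function, or the failure of (G4) for one disc of a net. Condition on the base spheres and on the shake of $x$. The count in question is then a sum of independent bounded terms, one for each $y$.

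By Lemma \ref{lem:shake}, each term has conditional mean $O(L^{-4})$. Regard these conditional means as functions of the independent base spheres $S_y$. For (G1) their sum has the expectation given in (L1). For (G4) its expectation is $O(Na_2^{d+1})=O(1)$. By Bernstein's inequality, the sum is within $1$ of its expectation except with probability $\exp(-L^3/C)$. By Lemma \ref{lem:spoil}, dropping the edges that are not isolated changes it by $O(L^{-1})$.

Apply Markov's inequality to the base spheres, and then Chernoff's inequality to the shakes. It is likely that, given the base spheres, every small event has probability at most $\exp(-L^{\ep/2})$.

\emph{Step 2: very small sets.} In this step and the next, condition on the set $X$. Its members are then independent with law $\PP_y$, and we may assume that $|X|=(1+o(1))N_o$.

Let $U\subset X$ have $k$ elements. Consider the base spheres outside $U$ that are near two points of $B(o,4r)$, at least $\varrho$ apart, on distinct members of $U$. By \eqref{eq:two}, each sphere does this with probability at most $L^C(k/N_o)^2$. Take $C_2$ large and suppose $k\le L^{-C_2}N_o$. The probability that some such $U$ has $C_3k$ of these spheres is at most
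\[
(3N_o/k)^k(L^Ck/N_o)^{C_3k}\le(k/N_o)^{C_3k/4}.
\]
So for large $C_3$ it is likely that every such $U$ has fewer than $C_3|U|$ of them.

\emph{Step 3: large events.} Let $\Omega$ be a fixed finite set. Suppose that each $U\subset X$ and $f:U\to\Omega$ determine a set $\cU$ of possible shaken spheres, in a way that depends only on $f$ and the members of $U$. By Chernoff's inequality and a union bound,
\begin{equation}\label{eq:count}
\#\{y\in X\setminus U:y\in\cU\}\ls N_o\PP_y(\cU)+|U|\log\frac{3|\Omega|N_o}{|U|}+L^{-C_2-1}N_o
\end{equation}
for all $(U,f)$, except with probability $\exp(-L^{-C_2-1}N_o)$. We need \eqref{eq:count} for two rules $(U,f)\mapsto\cU$, specified in Steps 5 and 6.

We also need the following inequality, for all $f$ with $|f_x|\le1$:
\begin{equation}\label{eq:mix}
\EE_y|\sM f|\le C\tau+\tau^{-1}N_o^{-2}\sum_{x,x'}k_\tau(\Pi_x,\Pi_{x'})(f_x,f_{x'}).
\end{equation}
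Use $|t|\le\tau+t^2/\tau$ and expand the square. The diagonal contributes $O(1/(\tau D))$. By (L3), the supremum over $f$ of the left side minus the double sum term has expectation $O(\tau)$. By (L1), changing one sheet changes this supremum by at most $C_\tau/N_o$. So by the bounded differences inequality, \eqref{eq:mix} fails with probability at most $\exp(-N_o/C_\tau)$.

A \emph{large event} is the failure of \eqref{eq:count} or \eqref{eq:mix} in one ball. By Markov's inequality it is likely that, given the base spheres, every large event has probability at most $\exp(-L^{-C}N_o)$.

\emph{Step 4: the local lemma.} Fix base spheres with all the likely properties. The variables are the vectors $\mathbf w_i$ of the first shake. A small event shares variables with at most $L^C$ events. A large event shares variables with at most $L^CN_o$ small events and $L^C$ large ones. Give small events the weight $2\exp(-L^{\ep/2})$ and large events the weight $h$. The local lemma provides a shake that avoids them all. This proves (G1) and (G4).

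\emph{Step 5: proof of (G2).} Let $|U|=\alpha N_o$, and let $U^*$ be the set of sheets to be counted. Form $U'\subset U$ by keeping each element with probability $10/(\tau D)$. Let $\cU$ be the set of spheres that have edges to two members of $U'$ at points at least $\varrho$ apart. Isolated contacts on one sheet are that far apart. So each $y\in U^*$ lies in $\cU\setminus U'$ with probability at least $\frac12$.

If $\alpha\le L^{-C_2}$, Step 2 gives $|U^*|\ls|U|/(\tau D)$. Otherwise, consider the area measure of the rescaled sheets in $U$, divided by $N_o$. It has mass $O(\alpha)$. It gives mass $O(\rho^n)$ to balls of radius $\rho\ge\varrho/2r$. So its truncated Newtonian potential is $O(\alpha^{2/n})$. By (L2), the mean of $\PP_y(\cU)$ is $O(\tau^{-2}\alpha^{1+2/n})$. Now \eqref{eq:count} gives
\[
|U^*|\ls\Big(\frac{\alpha^{2/n}}{\tau^2}+\frac{\log L}{\tau D}+\frac1L\Big)|U| .
\]

\emph{Step 6: proof of (G3).} By \eqref{eq:mix}, $\EE_y|\sM f|\to0$. Fix $\tau>0$ and round the values of $f$ to a finite $\tau^2$-net $\Omega$. This changes $\sM f$ by $O(\tau^2)$, both on $X$ and in $\EE_y$-mean. Form $U\subset X$ by keeping each element with probability $D^{-1/2}$, and put $f_U=D^{1/2}\mathbf 1_Uf$. A variance computation gives a choice of $U$ with $|U|=o(N_o)$ such that $|\sM f_U-\sM f|$ has mean $o(1)$, both over $X$ and under $\PP_y$.

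Apply \eqref{eq:count} to $\cU=\{y:|\sM f_U(y)|>\tau\}$, which has $\PP_y(\cU)\ls\tau$. It shows that $|\sM f|\le2\tau$ at all but $O(\tau N_o)$ sheets of $X$. Since $\sM f$ is bounded on $X$ by (G1), this proves (G3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sheets}(b) and (c)]
Apply the second shake. Consider the event that a given sheet ends up within $a$ of a given disc of radius $\sqrt{a_2}$ in another sheet. By Lemma \ref{lem:shake}, its probability is $O(L^{-2\ep})$. By (G4), it shares variables with $O(L^\ep)$ other such events of positive probability. The local lemma lets us avoid them all.

By transversality, each contact in $E_j$ persists. Its position and its gap vector change by $O(a_2)$, which is $o(h_j)$ by \eqref{eq:scales}. So its mark changes by $o(1)$. Part (b) now follows from isolation, and part (c) from (G1).
\end{proof}

\section{Poincar\'e inequalities for the contact graph}\label{app:poincare}

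We keep the notation of Appendix \ref{app:sheets}, and \emph{edge} now means isolated edge. If $Y=v+sz$ in the rescaled coordinates, then the normal part of $Y$ is constant on each affine plane $\Pi$. We denote it by $Y^\perp(\Pi)$.

\begin{lemm}\label{lem:discrete}
Let $p\in\{1,2\}$. Suppose the vectors $f_x\perp\Pi_x$ satisfy $\sum_X|f_x|^p\le2\sum_X|f_x-Y^\perp(\Pi_x)|^p$ for all $Y\in\cP_o$. Then
\[
\sum_{x\in X}|f_x|^p\ls D^{-1}\sum_{\text{edges }xy}\big(\nu_{xy}\cdot(f_y-f_x)\big)_+^p .
\]
\end{lemm}

\begin{proof}
Suppose not. Then along a sequence $h\to0$ the left side equals $N_o$ and the right side is $o(N_o)$. We may assume that $o$ and its frame converge. All norms below are normalized by $N_o$.

Take a plane $\Pi$ in the closure of $\mathbb A$. It can be tilted, about a point at unit distance from its point nearest the origin, to an admissible plane meeting the open unit ball. So $\kappa_\Pi\ne0$. The common normals occurring in $\kappa_\Pi$ span $\Pi^\perp$, and they occur with both signs. By (G1) and compactness, there is $\tau>0$ such that every $x$ has at least $2\tau D$ edges with $-\nu_{xy}\cdot f_x\ge2\tau|f_x|$.

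\emph{Step 1: uniform integrability.} Call $x$ \emph{stretched} if $\tau D$ of these edges have $\nu_{xy}\cdot(f_y-f_x)\ge\tau|f_x|$. The stretched sheets contribute $o(N_o)$ to $\sum|f_x|^p$. Any other $x$ has $\tau D$ neighbors with $|f_y|\ge\tau|f_x|$. Fix $\tau'>0$. By (G2), for all large $t$, the number of unstretched $x$ with $|f_x|>t$ is at most $\tau'\#\{y:|f_y|>\tau t\}$. Multiply by $t^{p-1}$ and integrate. Since $\tau'$ is arbitrary, $|f|^p$ is uniformly integrable along the sequence.

\emph{Step 2: compactness.} Since $\kappa_\Pi$ is even in $\nu$, (G1) shows that the sum of $\nu_{xy}\cdot(f_y-f_x)$ over all edges is $o(DN_o)$. So the sum of the absolute values is also $o(DN_o)$. Put $B(\Pi)=\int\nu\otimes\nu\,d\kappa_\Pi$, which is continuous and uniformly positive on $\Pi^\perp$. Then
\begin{equation}\label{eq:harm}
B(\Pi_y)f_y=\sM f(y)+o(1)\quad\text{in }\ell^1 .
\end{equation}
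By Step 1, we can truncate $f$ with arbitrarily small error. After passing to a subsequence, the truncated $f$ is the sum of three parts: a continuous function of $\Pi_x$, a bounded weakly null sequence, and a remainder as small in $\ell^1$ as we please. By (G1) and (G3), $\sM f$ is therefore arbitrarily close in $\ell^1$ to continuous functions of $\Pi_y$. By \eqref{eq:harm}, so is $f$. These continuous functions converge in $L^1(\mathbb A)$ to a limit $f_\infty$. By (G1),
\begin{equation}\label{eq:rigid}
\nu\cdot f_\infty(\Pi)=\nu\cdot f_\infty(\Pi')
\end{equation}
for almost every admissible pair meeting in the unit ball and every common normal $\nu$.

\emph{Step 3: the limit.} Condition \eqref{eq:rigid} is invariant under Euclidean motions. After averaging over motions near the identity and shrinking the ball slightly, we may assume that $f_\infty$ is smooth.

Fix a point $z$ of the ball and a vector $\nu\ne0$. Since $n-1\ge4$, admissibility is a nonempty, open, invariant relation on the connected Grassmannian of oriented $2$-planes in $\nu^\perp$. So $\nu\cdot f_\infty(z+P)$ is the same for all $P\perp\nu$. This defines a function of $\nu$ that is linear on every subspace of dimension $n-2$, and hence linear. Thus $f_\infty(z+P)=P^\perp Y(z)$ for some vector $Y(z)$.

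For two points $z,z'$, the difference $Y(z)-Y(z')$ is tangent to every plane through both. So it is parallel to $z-z'$. This forces $Y=v+sz$. Letting the averaging scale tend to zero gives $f_\infty=Y^\perp$ with $Y\in\cP_o$. By Step 1, $f-Y^\perp\to0$ in $\ell^p$. This contradicts the hypothesis on $f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sheets}(d)]
Take $p=1$ when $(j,r)$ is $(1,b)$ or $(2,b_2)$, and $p=2$ when $(j,r)=(0,\ell)$. We return to the unscaled metric. For $x\in X$, let $\Sigma_x$ be the part of the sheet in $B(o,4r)$. For $Y\in\cP_o$, put $\psi'=\psi-Y^\perp$, and let $f_x$ be the projection to $\Pi_x^\perp$ of the mean of $\psi'$ on $\Sigma_x$. Choose $Y$ to minimize $\sum|f_x|^p$. Then $f$ satisfies the hypothesis of Lemma \ref{lem:discrete}. Also $\sup_{B(o,4r)}|Y|^p$ is bounded by a constant times the mean of $|\psi|^p$ over these sheets.

We compare the $\beta$-means of $\psi'$ at the contacts on $\Sigma_x$ with its mean on $\Sigma_x$. Each difference is at most $C\log L$ times the Dirichlet norm. For $p=2$ we need more. Compare first with the means on discs of radius $b$. By Proposition \ref{prop:sheets}(c), the sum of the squared differences is at most
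\[
C\big(L^\ep(\log L)^2+K_0\ell^2\big)\ls D
\]
times the Dirichlet energy. Put $A_1=\log L$ and $A_2=1$. After absorbing errors of relative size $o(1)$, Lemma \ref{lem:discrete} becomes
\begin{equation}\label{eq:localP}
\sum_{x\in X}r^{-p}\|\psi'\|_{L^2(\Sigma_x)}^p\ls D^{-1}\sum_{\text{edges }e}g_e(\psi')_+^p+A_p\sum_{x\in X}\|\nabla\psi'\|_{L^2(\Sigma_x)}^p .
\end{equation}
For $Y\in\cP_o$ we have $|\nabla Y^\perp|\ls\sup|Y|$ and $|g_e(Y^\perp)|\ls(\varrho+h_j/r)\sup|Y|$. So we may replace $\psi'$ by $\psi$ on the right of \eqref{eq:localP}, at the cost
\[
C(A_pr+h_j/r)^p\sum_{x\in X}r^{-p}\|\psi\|^p_{L^2(\Sigma_x)} .
\]

The least squares fit $Y_o$ differs from $Y$ by at most a constant times the mean of $|\psi'|$. So the same estimate holds with $Y_o$ in place of $Y$. Suppose the supports of $\vartheta_o$ and $\vartheta_{o'}$ meet. Comparing the two fits on the overlap bounds $N_o\sup|Y_o-Y_{o'}|^p$ by the sum of the two right sides. Therefore, in the sum over $o$, these right sides control both $\psi-(T_r\psi)^\perp$ and its gradient.

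For $p=1$, multiply by $r^2$ and use $r^2/D=1/K_j$. This is \eqref{eq:P1}. For $p=2$, we obtain the bound for $\psi^\circ$ in \eqref{eq:P2}. We also obtain the same bound for $N$ times the squared $L^2$ norms of $W=T\psi$ and of the trace-free part of $\nabla W$. Integration by parts gives $\int(\mathrm{div}\,W)^2\le\int(|\nabla W|^2+C|W|^2)$. So these two norms control $\|W\|_{H^1}$, and \eqref{eq:P2} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sheets}(e)]
Take $(j,r)=(0,\ell)$. Suppose $X$ splits into two nonempty sets $U$ and $U'$ with no edges between them. By (G1) and (G2), both have at least $\alpha N_o$ elements, for a fixed $\alpha>0$. Fix a unit vector $v$. Let $f_x=v^\perp(\Pi_x)$ on $U$ and $f_x=0$ on $U'$. By Lemma \ref{lem:discrete}, $f$ is within $o(1)$ in $\ell^2$ of some $Y^\perp$ with $Y\in\cP_o$.

A nonzero element of $\cP_o$ has zero normal part only on a null set of planes. So $Y\to v$ and $Y\to0$, which is absurd. Hence each set $X$ is connected. The sets $X$ of neighboring net points overlap, and $M$ is connected.
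\end{proof}

\end{document}
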